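\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\title{Bounds on $(a:b)$-choosability that do not depend\\ on the order of the graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gutner and Tarsi proved that the $k^{th}$ choice number of a graph satisfies $ch_k(G)\le k(\chi(G)+\epsilon)$ once $k$ exceeds a threshold that grows with the order of $G$. We show that the threshold need depend only on $\epsilon$ and the maximum degree $\Delta$, even when $\chi$ is replaced by the fractional chromatic number. Our bound holds for every $k$. For $k=1$ it shows that bipartite graphs have choice number at most $\sqrt{\Delta}(\log\Delta)^{O(1)}$, where the previous bound was of order $\Delta/\log\Delta$. We apply the method to a question of Erd\H{o}s, Rubin and Taylor: every $(a:b)$-choosable graph is $(c:d)$-choosable, provided that $c/d\ge 2a/b$ and $d$ is large in terms of $a$ alone.
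\end{abstract}

\section{Introduction}

Graphs are finite and simple, and logarithms are natural unless a base is shown. We say that $G=(V,E)$ is {\em $(a:b)$-choosable} if, however each vertex $v$ is given a list $S(v)$ of $a$ colors, one can select $b$ colors from each list so that adjacent vertices receive disjoint selections. The least $a$ for which $G$ is $(a:k)$-choosable is the {\em $k^{th}$ choice number} $ch_k(G)$, and $ch(G)=ch_1(G)$. The {\em fractional chromatic number} $\chi_f(G)$ is the least $r$ such that some random independent set contains each vertex with probability at least $1/r$. Thus $ch_k(G)\ge k\chi_f(G)$. A graph is {\em $D$-degenerate} if its vertices can be ordered so that each has at most $D$ earlier neighbors. The results are stated in this section and proved in the following three.

Gutner and Tarsi~\cite{GT} showed that $ch_k(G)\le k(\chi(G)+\epsilon)$ for all $k\ge k_0(G,\epsilon)$. Alon, Tuza and Voigt~\cite{ATV} showed that the minimum of $ch_k(G)/k$ is exactly $\chi_f(G)$. The idea behind such bounds is to hand each color to a random independent set. With Chernoff's inequality and a union bound over the vertices, this gives $ch_k(G)\le(1+\epsilon)k\chi_f(G)$ as soon as $k$ is a large enough multiple of $\epsilon^{-2}\log|V|$. The local lemma cannot replace the union bound here, even if the degrees are bounded, because one color may occur in arbitrarily many lists. Our main theorem removes the dependence on $|V|$.

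\begin{theo}
\label{main}
There is an absolute constant $\kappa$ with the following property. Let $\Delta\ge3$, $1\le D\le\Delta$ and $0<\epsilon\le1/2$. If $G$ is $D$-degenerate and has maximum degree at most $\Delta$, then for every $k\ge1$
\[
ch_k(G)\le\chi_f(G)\Bigl((1+\epsilon)k+(\epsilon^{-1}\log\Delta)^{\kappa}\sqrt{kD}\Bigr).
\]
\end{theo}

\begin{coro}
\label{uniform}
Let $\Delta\ge3$ and $0<\epsilon\le1/2$. There is $k_0=\Delta(\epsilon^{-1}\log\Delta)^{O(1)}$ such that
$ch_k(G)\le(1+\epsilon)k\chi_f(G)$ for all $k\ge k_0$ and all graphs $G$ of maximum degree at most $\Delta$.
\end{coro}

We know of no earlier threshold that is independent of $|V|$. The maximum degree cannot be replaced by the degeneracy in this corollary, since $ch_k(K_{D,n})=k(D+1)$ when $n$ is large in terms of $k$ and $D$.

Theorem~\ref{main} is also of interest for $k=1$. Alon and Krivelevich~\cite{AK} conjectured that bipartite graphs have choice number $O(\log\Delta)$. Yu and Yu~\cite{YY} recently disproved this, with examples whose choice number is $\Omega((\log\Delta)^2/(\log\log\Delta)^3)$. The upper bound has remained of order $\Delta/\log\Delta$. Bradshaw, Mohar and Stacho~\cite{BMS} obtained $0.797\Delta/\log\Delta$ for large $\Delta$, and the constant $0.77$ is reported in~\cite{YY}. We save a power of $\Delta$.

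\begin{coro}
\label{bip}
Every bipartite graph of maximum degree $\Delta\ge3$ satisfies $ch(G)\le\sqrt{\Delta}\,(\log\Delta)^{O(1)}$.
\end{coro}

Erd\H{o}s, Rubin and Taylor~\cite{ERT} asked whether an $(a:b)$-choosable graph must be $(c:d)$-choosable when $c/d>a/b$. The theorem of~\cite{GT} gives a negative answer, with $d=1$ and $c/d$ arbitrarily large compared with $a/b$. Dvo\v{r}\'ak, Hu and Sereni~\cite{DHS} showed that even $(4:1)$-choosability does not imply $(8:2)$-choosability. Hu and Li~\cite{HL} and Gu and Xu~\cite{GX} found counterexamples with $c/d>a/b$ and $d$ arbitrarily large. On the positive side, the known sufficient condition is $c/d\ge2^{(1+o(1))a}$; see~\cite{GX}. In the next three statements, $o(1)$ is a function of $a$ alone that tends to zero.

\begin{theo}
\label{ert}
If $G$ is $(a:b)$-choosable, then for every $k\ge1$
\[
ch_k(G)\le\Bigl(\lfloor a/b\rfloor+\chi_f(G)-\frac12\Bigr)k+2^{(1/2+o(1))a}\sqrt{k}.
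\]
\end{theo}

For large $d$, the question therefore has a positive answer up to a factor of two.

\begin{coro}
\label{two}
There is $d_0(a)=2^{(1+o(1))a}$ such that every $(a:b)$-choosable graph is $(c:d)$-choosable whenever $c/d\ge2a/b$ and $d\ge d_0(a)$.
\end{coro}

By the results just quoted, the condition on $d$ cannot be dropped, and the factor $2$ cannot be replaced by $1$.

The {\em strong fractional choice number} $ch_f^s(G)$ is the infimum of the numbers $r$ such that $G$ is $(c:d)$-choosable whenever $c/d\ge r$. Gu and Xu~\cite{GX} placed its supremum over graphs of choice number $a$ between $a+\Omega(\sqrt a)$ and $2^{(1+o(1))a}$. We halve the exponent.

\begin{coro}
\label{strong}
If $ch(G)=a$, then $ch_f^s(G)\le2^{(1/2+o(1))a}$.
\end{coro}

The natural strengthening of Theorem~\ref{main} would delete the factor $\sqrt D$. It would make the bounds of Corollaries~\ref{uniform} and~\ref{bip} polylogarithmic in $\Delta$, and that of Corollary~\ref{strong} polynomial in $a$. We have neither proved nor disproved it.

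\section{Sharing random choices between neighbors}

Let $\Omega$ be a probability space, whose points we call {\em labels}. In the applications, a label records a random decision about every color. A typical label suits most vertices, but there may be no label that suits all of them. In this section we give each vertex a bounded number of labels that suit it. We then weight these labels so that adjacent vertices have nearly the same weights.

The first lemma combines the method of conditional probabilities~\cite{AS} with multiplicative reweighting, as used in boosting~\cite{FS}. A deletion argument makes the bounds independent of $|V|$. Subsequences are always listed by increasing index, and $[n]=\{1,\ldots,n\}$.

\begin{lemma}
\label{cover}
Let $N\ge2$, $0<\eta\le1/10$, $T=\lceil\eta^{-1}\log_2N\rceil$ and $Q=\lceil4T/\eta\rceil$. Let $B(v)$, $v\in V$, be nonempty subsets of a finite set $V$, each of size at most $N$, such that each element lies in $B(v)$ for at most $N$ values of $v$. For $u\in V$, let $F_u\subseteq\Omega^Q$ be an event of probability less than $\eta^Q$. Then there are labels $g_1,\ldots,g_n$ and sets $A(v),A'(v)\subseteq[n]$, with $|A(v)|=Q$ and $|A'(v)|=T$, such that
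\begin{enumerate}
\item[(i)] $(g_i)_{i\in A(u)}\notin F_u$ for every $u$;
\item[(ii)] $|A'(v)\setminus A(u)|\le6\eta T$ whenever $u\in B(v)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}\,
We begin with empty sets and introduce the labels one at a time. Call $v$ {\em active} while $|A'(v)|<T$. Give each pair $(v,u)$ with $u\in B(v)$ the weight $w(v,u)=2^{-|A'(v)\cap A(u)|}$, and put
\[
\Psi(v)=\sum_{u\in B(v)}w(v,u),\qquad
\Phi(u)=\sum_{v\ \mathrm{active},\ u\in B(v)}w(v,u).
\]
Let $P_u$ be the probability of $F_u$ when its first $|A(u)|$ coordinates are fixed to be $(g_i)_{i\in A(u)}$ and the others are random. We maintain the inequalities
\begin{equation}
\label{inv}
P_u<\eta^{Q-|A(u)|},\qquad
\Phi(u)\le N\Bigl(1-\frac\eta2\Bigr)^{|A(u)|},\qquad
\Psi(v)\le N\Bigl(\frac{1+3\eta}2\Bigr)^{|A'(v)|},
\end{equation}
which hold at the start. If $\Phi(u)>0$, then $\Phi(u)>2^{-T}$, and hence
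\[
|A(u)|<\frac2\eta(\log N+T\log2)<Q.
\]
When $|A(u)|<Q$, say that $u$ {\em rejects} a label if appending it to the sequence of $u$ would violate the first inequality in~(\ref{inv}). By Markov's inequality, $u$ rejects a random label with probability less than $\eta$.

Suppose that some vertex is active. Form a bipartite graph with the active vertices $v$ on the left, the vertices $u$ with $\Phi(u)>0$ on the right, and the weighted pairs $(v,u)$ as edges. Let $W>0$ be its total weight. By averaging, there is a label $g$ such that the right vertices rejecting $g$ meet edges of total weight at most $\eta W$. Delete these vertices. Then, for as long as possible, delete either a right vertex $u$ whose remaining edges weigh less than $\eta\Phi(u)$, or a left vertex $v$ whose remaining edges weigh less than $(1-3\eta)\Psi(v)$. The values of $\Phi$ and $\Psi$ are kept fixed during these deletions.

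Charge each lost edge to the end that was deleted first. The total loss is at most
\[
\eta W+\eta W+(1-3\eta)W<W,
\]
so some edge survives. Give $g$ the next index. Add this index to $A'(v)$ for each surviving left vertex $v$, and to $A(u)$ for each surviving right vertex $u$. This halves the weights of the surviving edges and changes no other weight. Thus $\Phi(u)$ is multiplied by at most $1-\eta/2$ for a surviving $u$, and $\Psi(v)$ by at most $(1+3\eta)/2$ for a surviving $v$. No value of $\Phi$ or $\Psi$ increases, so~(\ref{inv}) is preserved.

Each step enlarges $A'(v)$ for some active $v$, so eventually $|A'(v)|=T$ for all $v$. For $u\in B(v)$ we then have
\[
2^{-|A'(v)\cap A(u)|}\le\Psi(v)\le N2^{-T}e^{3\eta T},
\]
and therefore $|A'(v)\setminus A(u)|\le\log_2N+3\eta T\log_2e\le6\eta T$. Finally, extend each $A(u)$ to size $Q$ with new indices, each time choosing a label that $u$ does not reject. Now $P_u<1$ and all coordinates are fixed, which gives~(i). $\Box$

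\medskip
The sets $A(u)$ and $A(v)$ of two neighbors may still be very different. We obtain slowly varying weights by averaging over radii. This idea is taken from Ozawa~\cite{O}, who used it for covers in which every ball lies inside one member. Our balls are covered only in the sense of~(ii), so we work with distributions of maximum entropy. Throughout, $\|\cdot\|$ is the Euclidean norm, and square roots and minima of vectors are taken coordinatewise.

\begin{lemma}
\label{smooth}
For $\Delta\ge3$ and $0<\lambda\le1/2$ there is an integer $Q$, with $2\le Q\le(\lambda^{-1}\log\Delta)^{O(1)}$, for which the following holds. Let $G=(V,E)$ have maximum degree at most $\Delta$, let $\Omega$ be any probability space, and let $F_v\subseteq\Omega^Q$, $v\in V$, be events of probability at most $Q^{-Q}$. Then there are labels $g_1,\ldots,g_n$, sets $A(v)\subseteq[n]$ of size $Q$, and nonzero vectors $\xi_v\in\{0,\ldots,Q\}^n$ supported in $A(v)$, such that $(g_i)_{i\in A(v)}\notin F_v$ for every $v$, and
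\[
\|\xi_u-\xi_v\|\le\lambda\|\xi_v\|\qquad\text{whenever }uv\in E.
\]
\end{lemma}

\noindent{\bf Proof}\,
Let $R\ge100$ be an integer, to be chosen at the end. Apply Lemma~\ref{cover} with $\eta=1/R$, $N=\Delta^{R+1}$, and $B(v)$ the ball of radius $R$ around $v$. We have $R<Q=O(R^3\log\Delta)$, so $Q^{-Q}<\eta^Q$, as that lemma requires.

Let $\tau_x$ be the uniform distribution on $A'(x)$. For $0\le j\le R$, let $\mathcal K_j(v)$ be the convex hull of the distributions $\tau_x$ with $x$ at distance at most $j$ from $v$. Let $\theta_{j,v}$ maximize the entropy $H(\theta)=-\sum_i\theta(i)\log\theta(i)$ over $\mathcal K_j(v)$, and let $H_j(v)$ be the maximum. Every member of $\mathcal K_R(v)$ has support of size at most $NT$, and by~(ii) has mass at most $6/R$ outside $A(v)$. Consequently
\begin{equation}
\label{entropy}
H_R(v)\le\log2+\log Q+\frac6R\log(NT)=O(\log(R\Delta)).
\end{equation}

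We recall a standard inequality (see~\cite{Cs}). Suppose that $\theta^*$ maximizes entropy over a convex set containing $\theta$. The derivative of $H$ at $\theta^*$ in the direction $\theta-\theta^*$ is nonpositive. Hence the support of $\theta^*$ contains that of $\theta$, and $-\sum_i\theta(i)\log\theta^*(i)\le H(\theta^*)$. Using $\log y\ge2(1-y^{-1/2})$, we get
\begin{equation}
\label{pyth}
H(\theta^*)-H(\theta)\ge\sum_i\theta(i)\log\frac{\theta(i)}{\theta^*(i)}
\ge\bigl\|\sqrt\theta-\sqrt{\theta^*}\bigr\|^2.
\end{equation}

Let $uv\in E$ and $1\le j\le R-1$. Both $\mathcal K_j(u)$ and $\mathcal K_j(v)$ contain $\mathcal K_{j-1}(v)$ and are contained in $\mathcal K_{j+1}(v)$. Two applications of~(\ref{pyth}) with $\theta^*=\theta_{j+1,v}$, and the triangle inequality, give
\[
\bigl\|\sqrt{\theta_{j,u}}-\sqrt{\theta_{j,v}}\bigr\|^2\le4\bigl(H_{j+1}(v)-H_{j-1}(v)\bigr).
\]
Let $\theta_v$ be the average of $\theta_{1,v},\ldots,\theta_{R-1,v}$. The function $(\sqrt y-\sqrt z)^2$ is jointly convex and the right-hand sides telescope, so
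\begin{equation}
\label{near}
\bigl\|\sqrt{\theta_u}-\sqrt{\theta_v}\bigr\|^2\le\frac{8H_R(v)}{R-1}.
\end{equation}

Put $\xi_v(i)=\lfloor Q\sqrt{\theta_v(i)}\rfloor$ for $i\in A(v)$, and $\xi_v(i)=0$ otherwise. Then
\[
\bigl\|\xi_v/Q-\sqrt{\theta_v}\bigr\|^2\le\frac1Q+\frac6R\le\frac7R,
\]
and in particular $\|\xi_v\|\ge Q/2$. Together with~(\ref{entropy}) and~(\ref{near}), this yields
$\|\xi_u-\xi_v\|^2/\|\xi_v\|^2=O(R^{-1}\log(R\Delta))$. That is at most $\lambda^2$ for a suitable $R\le(\lambda^{-1}\log\Delta)^{O(1)}$. $\Box$

\medskip
We shall use Lemma~\ref{smooth} twice, both times in the following way. Call a pair $(\xi,\zeta)$ of vectors in $\{0,\ldots,Q\}^Q$ {\em close} if $\xi\ne0$, $\zeta\le\xi$ coordinatewise, and $\|\xi-\zeta\|\le\lambda\|\xi\|$. These conditions imply $\zeta\ne0$. There are at most $(Q+1)^{2Q}\le Q^{4Q}$ close pairs. We may therefore let $F_v$ be a union of two events for each close pair, provided that each has probability at most $Q^{-6Q}$.

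For an edge $uv$, the vector $\zeta_{uv}=\min(\xi_u,\xi_v)$ is supported in $A(u)\cap A(v)$. The pair $(\xi_v,\zeta_{uv})$, restricted to $A(v)$, is close, and so is $(\xi_u,\zeta_{uv})$ restricted to $A(u)$. Each end of the edge can thus compare itself with $\zeta_{uv}$ using only its own labels.

\section{The $k$th choice number and the maximum degree}

In this section we prove Theorem~\ref{main} and its two corollaries. In both lemmas below, $G=(V,E)$ has maximum degree at most $\Delta$, where $\Delta\ge3$. We are also given a random independent set $Y$ of $G$, and we write $x_v=Pr(v\in Y)$.

The first step replaces $Y$ by a uniform choice from a bounded number of independent sets. It uses rounding by exponential clocks, as in~\cite{BNS}.

\begin{lemma}
\label{clocks}
For $0<\beta\le1/2$ there is an integer $p=p(\Delta,\beta)$, with $2\le p\le(\Delta/\beta)^{O(1)}$, and there are independent sets $I_1,\ldots,I_p$, such that each vertex $v$ belongs to at least $(x_v-\beta)p$ of them.
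\end{lemma}

\noindent{\bf Proof}\,
Take $Q$ from Lemma~\ref{smooth} with $\lambda=\beta/(7\Delta)$, and let $p=\lceil3\lambda^{-2}Q\log Q\rceil$. A label consists of a copy $Y(c)$ of $Y$ and an exponential variable $Z(c)$ of mean one, for each $c\in[p]$, all independent. Given a sequence of labels $(Y_i,Z_i)$ and a nonzero vector $\xi\ge0$, define $Y^\xi(c)=Y_i(c)$, where $i$ is the first index in the support of $\xi$ that minimizes $Z_i(c)/\xi(i)^2$.

Fix a close pair $(\xi,\zeta)$ and take $Q$ independent random labels. Then $Y^\xi(c)$ is distributed as $Y$. An index $i$ with $\zeta(i)>0$ is selected for both $\xi$ and $\zeta$ if $Z_j(c)>Z_i(c)\xi(j)^2/\zeta(i)^2$ for all $j\ne i$. This has probability
\[
\frac{\zeta(i)^2}{\zeta(i)^2+\sum_{j\ne i}\xi(j)^2}\ge\frac{\zeta(i)^2}{\|\xi\|^2}.
\]
Summing over $i$, we find that $Y^\xi(c)=Y^\zeta(c)$ with probability at least $\|\zeta\|^2/\|\xi\|^2\ge1-2\lambda$.

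Let $F_v$ be the event that, for some close pair, either $v\in Y^\xi(c)$ for fewer than $(x_v-\lambda)p$ values of $c$, or $Y^\xi(c)\ne Y^\zeta(c)$ for more than $3\lambda p$ values of $c$. For a fixed pair, Hoeffding's inequality bounds the probability of each alternative by $e^{-2\lambda^2p}\le Q^{-6Q}$.

Apply Lemma~\ref{smooth}, and put $P(v)=\{c\in[p]:v\in Y^{\xi_v}(c)\}$. Then $|P(v)|\ge(x_v-\lambda)p$. Suppose that $uv\in E$ and $c\in P(u)\cap P(v)$. No independent set contains both $u$ and $v$, so one of $Y^{\xi_u}(c)$ and $Y^{\xi_v}(c)$ differs from $Y^{\zeta_{uv}}(c)$. Hence $|P(u)\cap P(v)|\le6\lambda p$.

Let $I_c$ consist of the vertices $v$ such that $c\in P(v)$ and $c\notin P(u)$ for all neighbors $u$ of $v$. These sets are independent, and $v$ lies in at least $(x_v-\lambda-6\lambda\Delta)p\ge(x_v-\beta)p$ of them. $\Box$

\medskip
The second step shrinks the lists until adjacent lists are almost disjoint. We select among $I_1,\ldots,I_p$ by comparing Gaussian projections, a rounding method familiar from~\cite{KMS}.

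\begin{lemma}
\label{shrink}
For $0<\epsilon\le1/2$ there is a number $\Lambda=\Lambda(\Delta,\epsilon)$, with $1\le\Lambda\le(\epsilon^{-1}\log\Delta)^{O(1)}$, for which the following holds. Let each vertex $v$ have a list $S(v)$ of at most $K$ colors, and put $s=\Lambda+\epsilon K/\Delta^2$.
\begin{enumerate}
\item[(i)] There are sets $S'(v)\subseteq S(v)$ with $|S'(v)|\ge(1-\epsilon)x_v|S(v)|-s$, such that $|S'(u)\cap S'(v)|\le s$ for every edge $uv$.
\item[(ii)] If $G$ is $D$-degenerate, where $1\le D\le\Delta$, then there are sets $C(v)\subseteq S(v)$, disjoint for adjacent vertices, with
\[
|C(v)|\ge(1-\epsilon)x_v|S(v)|-2D\Lambda-2\epsilon K/\Delta.
\]
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}\,
Take $I_1,\ldots,I_p$ from Lemma~\ref{clocks} with $\beta=\epsilon/(2\Delta^2)$, and let $y_v\ge x_v-\beta$ be the fraction of these sets that contain $v$. Put
\[
\gamma=\frac{\epsilon}{8\sqrt{\log p}},\qquad
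\lambda=\frac{\gamma}{\sqrt{8\log(16p/\beta)}}.
\]
Take $Q$ from Lemma~\ref{smooth} for this $\lambda$, and put
\[
m=\lceil6\epsilon^{-1}Q\log Q+\beta K\rceil,\qquad
\Lambda=12\epsilon^{-1}Q\log Q+2.
\]
Then $2m\le s$. Since $\log p=O(\log(\Delta/\epsilon))$, the number $\Lambda$ has the stated size.

A label $g$ now consists of independent standard normal variables $g(c,j)$, one for each color $c\in\bigcup_vS(v)$ and each $j\in[p]$. Given a sequence of labels $g_i$ and a vector $\xi$, write $h^\xi(c,j)=\sum_i\xi(i)g_i(c,j)$. Say that $\xi$ {\em awards} $c$ to $v$ if there is $j$ with $v\in I_j$ such that
\[
h^\xi(c,j)>h^\xi(c,j')+\gamma\|\xi\|\qquad\text{for all }j'\ne j.
\]
Call $c$ {\em unstable} for $(\xi,\zeta)$ if $|h^\xi(c,j)-h^\zeta(c,j)|>\gamma\|\xi\|/2$ for some $j$.

Fix a close pair $(\xi,\zeta)$ and take $Q$ independent random labels. For each $c$, the variables $Z_j=h^\xi(c,j)/\|\xi\|$ are independent standard normals. Let $Z^*=\max_{j>1}Z_j$. Shifting the density of $Z_1$, and then using Jensen's inequality and $\mathbb E\max_jZ_j\le\sqrt{2\log p}$, we obtain
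\[
Pr(Z_1>Z^*+\gamma)
=\frac1p\,\mathbb E\bigl(e^{-\gamma Z_1-\gamma^2/2}\mid Z_1>Z^*\bigr)
\ge\frac1p\,e^{-\gamma\sqrt{2\log p}-\gamma^2/2}
\ge\frac{1-\epsilon/2}p.
\]
The number of colors of $S(v)$ awarded to $v$ is therefore binomial, with mean $\nu\ge(1-\epsilon/2)y_v|S(v)|$. If it is less than $(1-\epsilon)y_v|S(v)|-m$, it falls below its mean by at least $\epsilon\nu/2+m$. This is impossible if $\nu=0$. Otherwise, by Chernoff's inequality, it has probability at most
\[
\exp\Bigl(-\frac{(\epsilon\nu/2+m)^2}{2\nu}\Bigr)\le e^{-\epsilon m}\le Q^{-6Q}.
\]
Each color is unstable with probability at most $2p\exp(-\gamma^2/(8\lambda^2))=\beta/8$, independently of the others. As $m\ge\beta K$, the probability that $S(v)$ contains at least $m$ unstable colors is at most
\[
\Bigl(\frac{eK\beta}{8m}\Bigr)^m\le e^{-m}\le Q^{-6Q}.
\]

Let $F_v$ be the union of these two events over all close pairs, and apply Lemma~\ref{smooth}. Let $S'(v)$ consist of the colors of $S(v)$ that $\xi_v$ awards to $v$. Then
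\[
|S'(v)|\ge(1-\epsilon)x_v|S(v)|-\beta K-m\ge(1-\epsilon)x_v|S(v)|-s.
\]
Suppose that $uv\in E$ and $c\in S'(u)\cap S'(v)$. The indices $j$ witnessing the two awards are different, because each $I_j$ is independent. If $c$ were stable for both $(\xi_u,\zeta_{uv})$ and $(\xi_v,\zeta_{uv})$, then each of these indices would be the unique maximizer of $h^{\zeta_{uv}}(c,\cdot)$. So $c$ is unstable for one of the two pairs, and $|S'(u)\cap S'(v)|\le2m\le s$. This proves~(i).

For~(ii), order the vertices so that each has at most $D$ earlier neighbors, and remove from $S'(v)$ the sets $S'(u)$ of those neighbors. What remains has size at least $(1-\epsilon)x_v|S(v)|-(D+1)s$, and $(D+1)s\le2D\Lambda+2\epsilon K/\Delta$. $\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{main}}\,
Let $r=\chi_f(G)$, so that $r\le2\Delta$, and choose $Y$ with $x_v\ge1/r$ for all $v$. We apply Lemma~\ref{shrink} with $\epsilon/20$ in place of $\epsilon$, to lists of size exactly $K$. Write $\Lambda=\Lambda(\Delta,\epsilon/20)$.

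\smallskip
\noindent{\bf Case 1:}\, $k\ge D$.

\noindent
Part~(ii) gives sets, disjoint for adjacent vertices, of size at least $(1-\epsilon/4)K/r-2D\Lambda$. This is at least $k$ when $K=\lceil(1+\epsilon)r(k+2D\Lambda)\rceil$. Since $D\le\sqrt{kD}$, we get
\[
ch_k(G)\le r\bigl((1+\epsilon)k+4\Lambda\sqrt{kD}\bigr).
\]

\noindent{\bf Case 2:}\, $k<D$.

\noindent
Put
\[
\ell=40k\log\Delta,\qquad M=\lceil160\Lambda\sqrt{kD}\log\Delta\rceil,\qquad K=\lceil2r(M+2\Lambda)\rceil.
\]
It suffices to prove that $ch_k(G)\le K$. Greedy coloring gives $ch_k(G)\le k(D+1)\le\Delta^2$, so we may assume that $K\le\Delta^2$. Then $s\le2\Lambda$. After discarding surplus colors, part~(i) gives lists $S'(v)$ of size $M$ such that adjacent lists share at most $2\Lambda$ colors.

Order the vertices so that each has at most $D$ earlier neighbors. For each $v$, at least $M/2$ colors of $S'(v)$ occur in the new lists of at most $4\Lambda D/M$ earlier neighbors. Let every vertex mark every color of its new list independently with probability $q=4\ell/M$. The choice of $M$ ensures that $q\le1$ and $4q\Lambda D/M\le1/2$.

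Let $C(v)$ be the set of colors marked at $v$ and at no earlier neighbor. These sets are disjoint for adjacent vertices. The variable $|C(v)|$ is a sum of independent indicators, one for each color, and its mean is at least $qM/4=\ell\ge2k$. Therefore
\[
Pr(|C(v)|<k)\le e^{-\ell/8}\le\Delta^{-5}.
\]
This event is mutually independent of the corresponding events at distance greater than two from $v$, hence of all but at most $\Delta^2$ of the others. Since $e\Delta^{-5}(\Delta^2+1)<1$, the local lemma~\cite{AS} gives an outcome in which $|C(v)|\ge k$ for every $v$. $\Box$

\medskip
\noindent{\bf Proof of Corollary~\ref{uniform}}\,
Apply Theorem~\ref{main} with $D=\Delta$ and with $\epsilon/2$ in place of $\epsilon$. The second term in the parentheses is at most $\epsilon k/2$ once $k\ge4\epsilon^{-2}\Delta(2\epsilon^{-1}\log\Delta)^{2\kappa}$. $\Box$

\medskip
\noindent{\bf Proof of Corollary~\ref{bip}}\,
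Take $k=1$, $D=\Delta$ and $\epsilon=1/2$ in Theorem~\ref{main}, and use $\chi_f(G)\le2$. $\Box$

\section{From $(a:b)$-choosability to $(c:d)$-choosability}

Throughout this section $G=(V,E)$ is $(a:b)$-choosable, $t=\lfloor a/b\rfloor$, and $r=\chi_f(G)\le a/b$. We assume that $a\ge2$, since otherwise $G$ has no edges. Saxton and Thomason~\cite{ST} proved that a graph of average degree $z$ has choice number at least $(1-o(1))\log_2z$ as $z\to\infty$. Every subgraph of $G$ has choice number at most $a$, so $G$ is $D$-degenerate for a positive integer $D=D(a)=2^{(1+o(1))a}$.

The maximum degree of $G$ may be arbitrarily large. We therefore divide $G$ into layers and apply the previous section to a few layers at a time. The first lemma is a random version of the usual bad list assignment for unbalanced complete bipartite graphs~\cite{ERT}.

\begin{lemma}
\label{few}
For every $X\subseteq V$, at most $a^{a+1}|X|$ vertices outside $X$ have $t$ or more neighbors in $X$.
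\end{lemma}

\noindent{\bf Proof}\,
Let $Z$ be the set of these vertices, and suppose that $|Z|>a^{a+1}|X|$. Give the vertices of $X$ pairwise disjoint lists of size $a$. For each $v\in Z$, fix $t$ neighbors in $X$ and choose a uniformly random $b$-subset of the list of each, all choices being independent. Let $S(v)$ be the union of these subsets, together with $a-tb<b$ new colors.

Fix a selection of $b$ colors at every vertex of $X$. With probability $\binom ab^{-t}\ge a^{-a}$, the $t$ subsets chosen for $v$ coincide with the selections at those neighbors. In that case fewer than $b$ colors remain for $v$. There are at most $2^{a|X|}$ selections on $X$, and $2^{a|X|}\exp(-a^{-a}|Z|)<1$. Thus for some choice of the lists no selection on $X$ extends to $Z$, a contradiction. $\Box$

\begin{lemma}
\label{layers}
Let $J\ge1$ be an integer and put $\Delta=4D(4a^{a+1})^{J+1}$. There is a partition of $V$ into possibly empty sets $V_i$, $i\in\mathbb Z$, such that
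\begin{enumerate}
\item[(i)] each vertex of $V_i$ has at most $t-1$ neighbors in $\bigcup_{j\le i-2}V_j$;
\item[(ii)] each set $V_i\cup\cdots\cup V_{i+J}$ induces a graph of maximum degree at most $\Delta$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof}\,
Start with $X_0=V$ and $X_i=\emptyset$ for $i\ge1$. Add vertices one at a time by the following rules, for as long as this enlarges some set.
\begin{enumerate}
\item For $i\ge1$, add to $X_i$ a vertex that lies in $X_{i+1}$ or has at least $t$ neighbors in $X_{i+1}$.
\item For $i\ge J+1$, add to $X_i$ a vertex of degree greater than $\Delta$ in $G[X_{i-J-1}]$.
\end{enumerate}
Let $\beta=1/(4a^{a+1})$. We claim that $|X_i|\le\beta^i|V|$ for all $i$ at all times. Suppose that this held just before a vertex was added to $X_i$. As the sets only grow, each member of $X_i$ still satisfies the condition under which it was added. By Lemma~\ref{few}, the number of vertices satisfying the first condition is at most
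\[
(1+a^{a+1})|X_{i+1}|\le\beta^i|V|/2.
\]
When the second rule applies, degeneracy shows that the number satisfying its condition is at most
\[
2D|X_{i-J-1}|/\Delta\le\beta^i|V|/2.
\]
This proves the claim. It follows that the process stops, with $X_0\supseteq X_1\supseteq\cdots$ and $X_i=\emptyset$ for large $i$.

Put $V_{-i}=X_i\setminus X_{i+1}$ for $i\ge0$, and $V_i=\emptyset$ for $i>0$. A vertex outside $X_{i+1}$ has fewer than $t$ neighbors in $X_{i+2}$, which gives~(i). A vertex of $X_i\setminus X_{i+J+1}$ has at most $\Delta$ neighbors in $X_i$, which gives~(ii). $\Box$

\medskip
\noindent{\bf Proof of Theorem~\ref{ert}}\,
Put
\[
\rho=\frac1{20a},\qquad J=\lceil\rho^{-1}\log(1/\rho)\rceil,\qquad \epsilon=\frac{\rho}{4aJ^2},
\]
and take $\Delta$ and the layers $V_i$ from Lemma~\ref{layers}. The numbers $J$, $1/\epsilon$, $\log\Delta$ and $\Lambda=\Lambda(2\Delta+1,\epsilon)$ are all at most $a^{O(1)}$. It is enough to show that
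\begin{equation}
\label{goal}
ch_k(G)\le\Bigl(t+r-\frac12\Bigr)k+a^{O(1)}\sqrt{kD}.
\end{equation}

\noindent{\bf Case 1:}\, $k<D$.

\noindent
Let $G_0$ be the spanning subgraph whose edges lie within a layer or join consecutive layers. Its maximum degree is at most $2\Delta$. Suppose that we have selected $tk$ colors at each vertex, disjointly along the edges of $G_0$. Go through the layers in increasing order. By Lemma~\ref{layers}(i), each vertex can keep $k$ of its $tk$ colors while avoiding those kept by its earlier neighbors. Hence $ch_k(G)\le ch_{tk}(G_0)$. Since $t,r\le a$ and $k\le\sqrt{kD}$, Theorem~\ref{main} bounds this by $a^{O(1)}\sqrt{kD}$.

\smallskip
\noindent{\bf Case 2:}\, $k\ge D$.

\noindent
Let $K=\lceil(r+1/2)(k+12J^2D\Lambda)\rceil$. We show that lists of size $(t-1)k+K$ suffice, which implies~(\ref{goal}).

We build the selected sets $C(v)$ gradually. They start empty, never exceed size $k$, and remain disjoint for adjacent vertices. The stages are indexed by the integers, in increasing order. Stage $i$ involves the sets
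\[
U=V_i\cup\cdots\cup V_{i+J},\qquad U^-=U\setminus V_{i+J},
\]
and only vertices of $U^-$ receive colors. Only finitely many stages have $U\ne\emptyset$. Each $v\in U$ holds a {\em reserve} $P(v)\subseteq S(v)$ of at most $K$ colors, disjoint from $C(v)$ and from $C(u)$ for every neighbor $u$.

At the start of stage $i$, colors have been given only to layers of index at most $i+J-2$. By Lemma~\ref{layers}(i), each newly arrived vertex $v\in V_{i+J}$ can therefore be given a reserve of exactly $K$ colors.

Form an auxiliary graph with a vertex $v'$ for each $v\in U$ and a vertex $v''$ for each $v\in U^-$. Join $u''$ to $v''$ when $uv\in E$, and join $u'$ to $v''$ when $u=v$ or $uv\in E$. This graph is $(2D+1)$-degenerate and has maximum degree at most $2\Delta+1$. Give each copy of $v$ the list $P(v)$.

Define a random independent set of the auxiliary graph as follows. With probability $1-\rho$, take all the vertices $v'$. With probability $\rho$, take $\{v'':v\in Y\cap U^-\}$, where $Y$ is a random independent set of $G$ containing each vertex with probability at least $1/r$. Put $z=2\epsilon K+6D\Lambda$. Lemma~\ref{shrink}(ii) gives sublists, disjoint along the auxiliary edges, of sizes at least
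\[
(1-\rho)|P(v)|-z\quad\text{at }v',\qquad\qquad \frac\rho r|P(v)|-z\quad\text{at }v''.
\]
The first becomes the new reserve of $v$. The colors of the second are offered to $v$, which adds them to $C(v)$ until $|C(v)|=k$. All the required disjointness conditions are preserved.

Each vertex takes part in $J+1$ consecutive stages and is offered colors in the last $J$ of them. After $j$ of these stages its reserve has size at least $(1-\rho)^jK-jz$. Since $(1-\rho)^J\le\rho$, the number of distinct colors offered to it is at least
\begin{align*}
\sum_{j=1}^J\Bigl(\frac\rho r\bigl((1-\rho)^jK-jz\bigr)-z\Bigr)
&\ge(1-2\rho)\frac Kr-2J^2z\\
&\ge(1-3\rho)\frac Kr-12J^2D\Lambda.
\end{align*}
As $r/(1-3\rho)\le r+4\rho r<r+1/2$, the last expression is at least $k$. Thus $|C(v)|=k$ for every $v$ at the end. $\Box$

\medskip
\noindent{\bf Proof of Corollary~\ref{two}}\,
Let $f(a)=2^{(1/2+o(1))a}$ be the coefficient of $\sqrt k$ in Theorem~\ref{ert}. If $d\ge4f(a)^2$, then
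\[
ch_d(G)\le\Bigl(\frac{2a}b-\frac12\Bigr)d+f(a)\sqrt d\le\frac{2a}b\,d\le c.\qquad\Box
\]

\noindent{\bf Proof of Corollary~\ref{strong}}\,
Theorem~\ref{ert} with $b=1$ gives $ch_k(G)/k\le2a+2^{(1/2+o(1))a}$ for every $k\ge1$. $\Box$

\end{document}
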